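\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{repmain}{Theorem \ref{main}}
\newtheorem*{repinv}{Theorem \ref{inv}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fE}{\mathfrak E}
\newcommand{\jj}{\mathbf j}
\newcommand{\hh}{\mathsf h}
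\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ple}{\preccurlyeq}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Diophantine properties of Furstenberg measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fishman, Simmons, and Urba\'nski showed that measures invariant under the Gauss map can violate Khinchine's theorem. We prove that for stationary measures of Zariski dense projective actions, such a failure is possible only on the line. Precisely, if $n\geq3$, then the Furstenberg measure of every Zariski dense random walk on $\SL_n(\R)$ with an exponential moment satisfies the Khinchine--Groshev theorem, on projective space and on every Grassmannian. No conformality, separation, arithmeticity, or dimension hypothesis is made. Examples include Bernoulli measures on the Rauzy gasket and on sets of vectors with bounded Jacobi--Perron digits. The main step is to show that diagonal translates of these measures in the space of lattices are invariant under a unipotent flow, up to an exponentially small error.
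\end{abstract}
\maketitle

\section{Introduction}

\begin{definition}
Fix $k,l\geq1$, put $n=k+l$, and let $\psi:\N\to(0,\infty)$ be nonincreasing. A real $l\times k$ matrix $\Theta$ is \emph{$\psi$-approximable} if
\[
\|\Theta q-p\|_\infty<\psi(\|q\|_\infty)
\]
has infinitely many solutions $q\in\Z^k\setminus\{0\}$, $p\in\Z^l$. A measure on the space of such matrices \emph{satisfies the Khinchine--Groshev theorem} if, for every such $\psi$, the $\psi$-approximable matrices form a null set when the series
\begin{equation}\label{series}
\sum_{q=1}^\infty q^{k-1}\psi(q)^l
\end{equation}
converges, and a set of full measure when it diverges.
\end{definition}

Lebesgue measure has this property. The case $k=1$ is Khinchine's theorem on simultaneous approximation, and $l=1$ concerns a single linear form.

{\bf Convention.} The letters $c,C$ stand for positive constants which may change from line to line, and $A\lesssim B$ means $A\leq CB$. Integer parts of vectors and matrices are taken entrywise.

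\subsection{Khinchine's theorem on fractals}
Kleinbock, Lindenstrauss, and Weiss \cite[Question 10.1]{KLW} asked whether Khinchine's theorem extends to their friendly measures, which they had shown to be extremal (see also \cite{Weiss,DFSU}). Fishman, Simmons, and Urba\'nski \cite{FSU} gave a negative answer. They constructed Ahlfors regular measures, by restricting the digits of continued fractions, which obey a zero--full law with a different series. It remained to find out which natural measures do obey the classical law.

For self-similar measures this is now known. Badly approximable points were shown to be null by Einsiedler, Fishman, and Shapira \cite{EFS} in special cases and by Simmons and Weiss \cite{SW} in general; see \cite{PSS} for extensions. Khalil and Luethi \cite{KL} obtained the full dichotomy for certain rational systems of large dimension. B\'enard, He, and Zhang then proved it for all irreducible self-similar measures on $\R$ and $\R^d$ \cite{BHZ1,BHZ2}. Their work has been extended to $C^{1+\alpha}$ images of self-similar measures by Shao \cite{Shao}, and to weighted problems for measures of product type by Aggarwal and Gorodnik \cite{AG} and by Zhang \cite{Zhang}. These dichotomies rest on a random walk whose expansion matches that of the diagonal flow encoding the approximation problem.

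The measures of \cite{FSU} come from projective maps of the line. In higher dimensions a typical projective system contracts different directions at different rates, and those directions vary from point to point, so there is no such match. We know of no earlier Khinchine theorem for systems of this kind.

\subsection{Furstenberg measures}
Let $\mu$ be a probability measure on $G=\SL_n(\R)$. We assume throughout that
\begin{itemize}
\item the support of $\mu$ generates a Zariski dense subgroup of $G$;
\item $\int\|g\|^\eps\,d\mu(g)<\infty$ for some $\eps>0$.
\end{itemize}
The Grassmannian $\Gr(k,n)$ then carries exactly one probability measure $\nu$ with $\nu=\int g_*\nu\,d\mu(g)$, the \emph{Furstenberg measure}. We identify a matrix $\Theta$ with its graph $\{(q,\Theta q)\}\in\Gr(k,n)$. The set of graphs has full $\nu$-measure.

\begin{repmain}
If $n\geq3$ and $1\leq k\leq n-1$, then the Furstenberg measure of $\mu$ on $\Gr(k,n)$ satisfies the Khinchine--Groshev theorem.
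\end{repmain}

In particular $\nu$-almost no matrix is badly approximable. The measure $\nu$ may have arbitrarily small dimension, and it need not be doubling.

\begin{remark}
The theorem is false for $n=2$. The law of a number whose continued fraction digits are independent and uniform in $\{1,2\}$ is a Furstenberg measure (take the digits two at a time), and it is carried by the badly approximable numbers.
\end{remark}

One might expect a counterexample of the same sort from a multidimensional continued fraction algorithm, since its matrices also preserve $\Z^n$. Theorem \ref{main} rules this out whenever those matrices generate a Zariski dense group and the digits are independent with an exponential moment. For example:

\begin{corollary}
The following measures on $\R^2$ satisfy Khinchine's theorem, both for simultaneous approximation and for linear forms:
\begin{itemize}
\item[(a)] the law of a point whose Jacobi--Perron digits are independent and uniform in $\{(0,1),(0,2),(1,2)\}$;
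\item[(b)] every Bernoulli measure with positive weights on the Rauzy gasket.
\end{itemize}
\end{corollary}
\begin{proof}
Both are stationary for finitely supported measures on $\SL_3(\Z)$, so only Zariski density needs checking. (For linear forms, pass to inverse transposes and identify a line with its orthogonal plane.) In (a), the digit $(a,b)$ acts by $(I+aE_{21}+bE_{31})P$ with $P$ a cyclic permutation matrix. The group generated contains $I+E_{21}$, $I+E_{31}$, and $P$, so it is $\SL_3(\Z)$. In (b), the generators are $I+N_i$ with $N_i=\sum_{j\neq i}E_{ij}$. The $N_i$ generate an irreducible semisimple subalgebra of $\mathfrak{sl}_3$ containing matrices of rank one. It is therefore not conjugate to $\mathfrak{so}(2,1)$, so it is $\mathfrak{sl}_3$.
\end{proof}

\subsection{Unipotent invariance}
Let $g_1,g_2,\ldots$ be independent with law $\mu$, and let $\lambda_1>\cdots>\lambda_n$ be the Lyapunov exponents. The products $g_1\cdots g_m$ converge to a random flag $\eta$, whose $k$-dimensional member has law $\nu$. Let $K$ be an orthonormal frame adapted to $\eta$, normalized as in Section \ref{background}, and put
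\[
a_T=\diag(e^{-lT/n}I_k,\ e^{kT/n}I_l),\qquad u(w)=I+wE_{k+1,k},\qquad z_T=a_TK^{-1}\Z^n .
\]
The short vectors of the lattice $z_T$ are the good rational approximations to the $k$-plane. Write $\chi=\lambda_k-\lambda_{k+1}$ and $m(t)=\lfloor t/\chi\rfloor$. Let $\cB_t$ be the $\sigma$-algebra generated by the $g_i$ with $i\leq m(t)$, and $\cD_t$ the one generated by the remaining $g_i$. For a function $f$ on the space of unimodular lattices, $\|f\|$ is the sum of its supremum norm and its Lipschitz constant, for the quotient of a right-invariant Riemannian metric.

\begin{repinv}
Let $n\geq3$ and $0<\eps<1$. There is $c>0$ such that for all large $T$, all $f$, and all $|w|\leq1$,
\[
\EE\,\big|\EE[f(u(w)z_T)-f(z_T)\mid\cB_{(1-\eps)T}]\big|\leq e^{-cT}\|f\|.
\]
\end{repinv}

We do not prove that $z_T$ equidistributes. This single direction of invariance, together with nondivergence, is enough to count rational points.

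Here is the idea. The last matrices $g_i$ which influence $z_T$ move it only along $u$. Two independent continuations of the same past determine the position transverse to the copy of $\SL_2$ containing $u$. When $n\geq3$, they do not determine how the continuation is projected onto the direction $u$, and this projection carries entropy. It follows that a certain family of projections has large fibers. We then show that large fibers force the image to be smooth at the relevant scale.

Several ingredients have precedents. Deriving invariance from an independence property is the idea of the high entropy method of Einsiedler and Katok \cite{EK}, and is related to the exponential drift of Benoist and Quint \cite{BQ1}. Our use of entropy across scales follows the spirit of Hochman \cite{Hochman} and Wu \cite{Wu}. The nondivergence argument adapts the marked flags of Kleinbock and Margulis \cite{KM}, as was done for other nondoubling measures in \cite{DFSU}. Counting by thickening in a tangent direction comes from the theory of rational points near manifolds \cite{BDV,BY}. The one deep external input is Li's theorem on Fourier decay \cite{Li}.

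Section \ref{background} collects facts about random matrix products. Section \ref{sectionnondiv} proves nondivergence, Section \ref{sectioninv} proves Theorem \ref{inv}, and Section \ref{sectionmain} deduces Theorem \ref{main}. Section \ref{sectionmain} uses only the statements of the results before it, so it can be read directly after Section \ref{background}.

\section{Random matrix products and Furstenberg measures}\label{background}

Events depending on $T$ hold \emph{with overwhelming probability} if, for some $c>0$, they fail with probability at most $e^{-cT}$ for all large $T$. For random quantities, $A\ple B$ means that for every $\eps>0$ we have $A\leq e^{\eps T}B$ with overwhelming probability. We write $A\approx B$ if $A\ple B\ple A$.

\subsection{Standard facts}
Let $\cF$ be the variety of full flags, $\eta_0$ the standard flag, $\gamma_m=g_1\cdots g_m$, and $\lambda_*=\min_i(\lambda_i-\lambda_{i+1})$. For $\zeta\in\cF$, let $K(\zeta)$ be the orthogonal matrix whose first $i$ columns span the $i$th subspace of $\zeta$ for every $i$, and whose first row is positive. (If that row has a zero entry, make any Borel choice of signs.) Put $K=K(\eta)$.

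Every irreducible representation $U$ of $G$ is strongly irreducible and proximal for $\mu$. We realize it inside a tensor product of exterior powers, with the induced inner product. Let $\lambda_U$ be its top exponent, and let $v_U(\zeta)$ be a unit vector in the highest weight line of $\zeta$. Facts (R1)--(R3) are due to Furstenberg, Goldsheid--Margulis, Guivarc'h--Raugi, Le Page, and Guivarc'h; see \cite[Chapters 10, 13, 14]{BQ2}.
\begin{itemize}
\item[(R1)] We have $\lambda_*>0$. The flag $\eta$ has as its law the unique stationary measure $\nu_\cF$ on $\cF$. Moreover $\eta=\gamma_m\eta^{(m)}$, where $\eta^{(m)}$ is the limit flag of $(g_i)_{i>m}$.
\item[(R2)] For each $\eps>0$ there is $c>0$ such that for all large $m$ and all unit $v\in U$, $\omega\in U^*$, with probability at least $1-e^{-cm}$,
\[
e^{(\lambda_U-\eps)m}\leq|\omega(\gamma_mv)|\leq\|\gamma_m\|_U\leq e^{(\lambda_U+\eps)m}.
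\]
\item[(R3)] For all unit $\omega\in U^*$ and $\delta>0$, we have $\nu_\cF\{\zeta:|\omega(v_U(\zeta))|\leq\delta\}\leq C\delta^c$.
\end{itemize}
The uniformity in $v$ and $\omega$ allows them to be random, provided they are independent of the matrices involved. For $m$ comparable to $T$, the singular values of $\gamma_m$ are $\approx e^{\lambda_im}$. For such $\omega,\omega'$, the projective distance satisfies
\begin{equation}\label{contract}
\dist(\omega\gamma_m,\omega'\gamma_m)\ple\|{\textstyle\bigwedge^2}\gamma_m\|/\|\gamma_m\|^2\ple e^{-\lambda_*m},
\end{equation}
where $\gamma_m$ acts on $U$. For $U=V:=\bigwedge^k\R^n$ the middle term is $\approx e^{-\chi m}$.

For a function $\Psi$ on $\Gr(k,n)$, let $\partial\Psi(\zeta)$ be its derivative under rotation of columns $k$ and $k+1$ of $K(\zeta)$. We need this case of \cite[Theorem 1.7]{Li}.
\begin{itemize}
\item[(R4)] There is $\eps_0>0$ such that the following holds for all large $A$. Let $\Psi\in C^2(\Gr(k,n))$ and $\rho:\cF\to[0,1]$. Suppose that $\|\Psi\|_{C^2}$ and the Lipschitz constant of $\rho$ are at most $A^{\eps_0}$, and that $|\partial\Psi|\geq A^{-\eps_0}$ on the support of $\rho$. Then $|\int e^{iA\Psi}\rho\,d\nu_\cF|\leq A^{-\eps_0}$.
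\end{itemize}
Such a phase is $(A^{C\eps_0},\rho)$ good in the sense of \cite[Definition 4.1]{Li}, because it factors through $\Gr(k,n)$ and so has zero derivative along the other simple roots.

\subsection{Three lemmas}

\begin{lemma}\label{poly}
For each $D$ there is an irreducible representation $U$ with the following property. If $P$ is a polynomial of degree at most $D$ in the entries of an orthogonal matrix, unchanged by sign changes of the columns, then $P(K(\zeta))=\omega(v_U(\zeta))$ for some $\omega\in U^*$. Consequently $\nu_\cF\{|P|\leq\delta\sup|P|\}\leq C\delta^c$ if $P\neq0$.
\end{lemma}
\begin{proof}
Such a $P$ is a polynomial in the orthogonal projections onto the columns, hence in the projections onto the subspaces of $\zeta$. The entries of the $i$th of these are quadratic forms in its unit Pl\"ucker vector $w_i$. Homogenizing with $|w_i|^2=1$ makes $P$ a linear form in $\bigotimes_iw_i^{\otimes2D}$. These tensors are highest weight vectors and span an irreducible representation. Now apply (R3).
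\end{proof}

\begin{lemma}\label{frame}
Let $m$ be comparable to $T$, and put $K_m=K(\gamma_m\eta_0)$. With overwhelming probability $K=K_m\mathbf n\mathbf b$, where $\mathbf n$ is lower unipotent, $\mathbf b$ is upper triangular, and
\[
|\mathbf n_{ij}|\ple e^{-(\lambda_j-\lambda_i)m}\quad(i>j),\qquad\|\mathbf b-I\|\ple e^{-\lambda_*m}.
\]
\end{lemma}
\begin{proof}
Write $\gamma_m=K_mDY$ with $D$ diagonal and $Y$ upper unipotent. By (R2) in the exterior powers, $|D_{ii}|\approx e^{\lambda_im}$. Since $D_{11}\cdots D_{ii}Y_{ij}$ is an $i\times i$ minor of $DY$, we get $\|Y\|\ple1$. By (R3), the leading principal minors of $YK(\eta^{(m)})$ are $\approx1$ in absolute value. Hence $Y\eta^{(m)}=\mathbf n'\eta_0$ with $\mathbf n'$ lower unipotent and $\|\mathbf n'\|\ple1$. Take $\mathbf n=D\mathbf n'D^{-1}$ and apply the Gram--Schmidt process. The resulting frame of $\eta$ is exponentially close to $K_m$. The entries of its first row are $\approx1$ in absolute value by Lemma \ref{poly}, so they are positive, and the frame is $K$.
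\end{proof}

Put $e=e_1\wedge\cdots\wedge e_k$ and $e'=e_1\wedge\cdots\wedge e_{k-1}\wedge e_{k+1}$. A \emph{jet} is a pair $\jj=(\alpha,\beta)$ of linear forms on $V$ with $\alpha(e)=1$ and $\beta(e)=0$. It defines a function $\varphi_\jj=\beta/\alpha$ on $\Gr(k,n)$. Call it \emph{$R$-bounded} if $|\alpha|,|\beta|,|\beta|^{-1}\leq R$.

\begin{lemma}\label{fourier}
Let $R\geq2$, let $\jj$ be $R$-bounded, and let $\jj'$ be a jet with $|\jj'|\leq R$. If $A:=|\tau|\,|\jj-\jj'|\geq R^C$, then
\[
\Big|\int e^{i\tau(\varphi_\jj-\varphi_{\jj'})}\,d\nu\Big|\leq CA^{-c}.
\]
Here $c$ and $C$ depend only on $\mu$.
\end{lemma}
\begin{proof}
Write $\jj'=(\alpha',\beta')$ and $(\dot\alpha,\dot\beta)=(\jj'-\jj)/|\jj'-\jj|$. Then
\[
\Psi:=\frac{\varphi_\jj-\varphi_{\jj'}}{|\jj-\jj'|}=\frac{q}{\alpha\alpha'},\qquad q=\beta\dot\alpha-\alpha\dot\beta .
\]
The homogeneous coordinate ring of the Grassmannian is factorial \cite{Samuel}. So if $q$ vanished on $\Gr(k,n)$, then $\alpha$ would divide $\beta$ or $\dot\alpha$. Both vanish at $e$, while $\alpha(e)=1$ and $\beta\neq0$. This would force $\dot\alpha=0$ and then $\dot\beta=0$, which is absurd. The minimum, over all $R$-bounded $\jj$ and unit $(\dot\alpha,\dot\beta)$, of the norm of $q$ on $\Gr(k,n)$ is thus a positive semialgebraic function of $R$. Hence it is at least $R^{-C}$.

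In the chart of graphs, $\alpha$ and $\alpha'$ lie in $[1/2,2]$ on a ball of radius $1/(CR)$ about $e$. On this ball $q$ is a polynomial of bounded degree, so $|\Psi|$ attains $R^{-C}$ there, whereas $\Psi(e)=0$. Rank one directions span the tangent space, so $|\partial\Psi|\geq R^{-C}$ at some flag over this ball. Now $\partial\Psi=P/(\alpha\alpha')^2$ for a polynomial $P$ in the frame, with $\sup|P|\geq R^{-C}$, and Lemma \ref{poly} applies to $P^2$ and $(\alpha\alpha')^2$.

Fix $\eps>0$ much smaller than $\eps_0$, and take the exponent in the hypothesis $A\geq R^C$ large in terms of $\eps$. Choose $\rho$ with Lipschitz constant at most $A^{C\eps}$, supported where $|P|,|\alpha\alpha'|\geq A^{-\eps}$, and equal to $1$ where both exceed $2A^{-\eps}$. Then $\int(1-\rho)\,d\nu_\cF\lesssim A^{-c\eps}$. Cut off $\Psi$ smoothly in the region $|\alpha\alpha'|<A^{-\eps}/2$ and apply (R4).
\end{proof}

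\section{Nondivergence}\label{sectionnondiv}
Write $\sys(z)$ for the length of a shortest nonzero vector of a lattice $z$.

\begin{theorem}\label{nondiv}
For all $C_0,\eps>0$ there is $c>0$ such that for all large $T$ and every positive diagonal $a\in G$ with $\|a\|\leq e^{C_0T}$,
\[
\PP\big(\sys(aK^{-1}\Z^n)<e^{-\eps T}\big)\leq e^{-cT}.
\]
\end{theorem}
\begin{proof}
For a rational subspace $W$, let $w_W$ be the wedge product of a basis of $W\cap\Z^n$, and put $F_W(\zeta)=\log|aK(\zeta)^{-1}w_W|^2$. Covolume is submodular:
\[
F_{W\cap W'}+F_{W+W'}\leq F_W+F_{W'}.
\]
By Lemma \ref{poly}, $e^{F_W}=\omega_W\circ v_U$ for a representation $U$ depending only on $n$. Define the function of $g_1,\ldots,g_m$
\[
f_m(W)=\log\big(|\omega_W\gamma_m|/\|\gamma_m\|_U\big).
\]
We have $v_U(\gamma_m\zeta)=\gamma_mv_U(\zeta)/|\gamma_mv_U(\zeta)|$. Applying (R3) to the numerator and to the denominator gives, for every value of $\gamma_m$,
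\begin{equation}\label{tail}
\nu_\cF\{\zeta:|F_W(\gamma_m\zeta)-f_m(W)|>y\}\leq Ce^{-cy}.
\end{equation}
Choosing one $\zeta$ which is good for four subspaces, we see that $f_m$ is submodular up to an additive constant. Also $f_0(W)\geq\sup F_W\geq0$, since a rotation can align $W$ with the largest entries of $a$.

Let $L=\lfloor\eps T\rfloor$ and $\Delta=C_1L$, with $C_1$ large depending only on $\mu$. Let $M$ be a multiple of $L$ comparable to $T$, with $M/T$ large in terms of $C_0$. With overwhelming probability, simultaneously for all $W$,
\begin{equation}\label{steps}
|f_{m+L}(W)-f_m(W)|\leq\Delta\quad(m=0,L,\ldots,M-L),\qquad|F_W(\eta)-f_M(W)|\leq\Delta.
\end{equation}
The first bound follows from the exponential moment, applied to the norms of the blocks $g_{m+1}\cdots g_{m+L}$ and their inverses. For the second, Lemma \ref{frame} and Markov's inequality show that, with overwhelming probability, at least half of all $\zeta$ have $K(\gamma_M\zeta)$ so close to $K$ that $|F_W(\gamma_M\zeta)-F_W(\eta)|\leq1$ for all $W$. Now use \eqref{tail}.

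Put $\theta(W)=-10\Delta j(n-j)$, where $j=\dim W$. Call $W$ \emph{low at time $m$} if $0<j<n$ and $f_m(W)\leq\theta(W)$. By \eqref{tail}, the following also holds with overwhelming probability: at each time $m=0,L,\ldots,M$ at which at most $n$ subspaces are low, each of them has $|F_W(\eta)-f_m(W)|\leq\Delta/2$.

On these events we show inductively that $f_m\geq\theta-3\Delta$ for $m=0,L,\ldots,M$. Suppose this holds up to time $m$. If $W,W'$ are incomparable, then
\[
\theta(W\cap W')+\theta(W+W')\geq\theta(W)+\theta(W')+20\Delta,
\]
so by submodularity they are not both low. Hence at each time up to $m$ the low subspaces form a chain, and there are at most $n$ of them. If $W$ is not low at time $m$, then $f_{m+L}(W)\geq\theta(W)-3\Delta$ by \eqref{steps}. If it is low, let $m'$ be the first time it was low. Then $f_{m'}(W)\geq\theta(W)-\Delta$, and both $f_{m'}(W)$ and $f_m(W)$ are within $\Delta/2$ of $F_W(\eta)$. So again $f_{m+L}(W)\geq\theta(W)-3\Delta$.

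Finally $F_W(\eta)\geq\theta(W)-4\Delta\geq-C\eps T$ for all $W$, with $C$ depending only on $\mu$. Take $W$ to be a line and rescale $\eps$.
\end{proof}

\section{Proof of Theorem \ref{inv}}\label{sectioninv}
This section is devoted to the invariance theorem.

\begin{theorem}\label{inv}
Let $n\geq3$ and $0<\eps<1$. There is $c>0$ such that for all large $T$, all $f$, and all $|w|\leq1$,
\[
\EE\,\big|\EE[f(u(w)z_T)-f(z_T)\mid\cB_{(1-\eps)T}]\big|\leq e^{-cT}\|f\|.
\]
\end{theorem}

Write $\gamma[s,t]=g_{m(s)+1}\cdots g_{m(t)}$ and $\gamma[t]=\gamma[0,t]$. Let $\xi,\xi[t]\in V$ be unit Pl\"ucker vectors of the $k$-planes of $\eta$ and $\eta^{(m(t))}$. Let $E$ be the span of $e_k,e_{k+1}$, and let $\Pi_0$ be the orthogonal projection onto $E$. A $2\times2$ matrix acts on $E$, and trivially on $E^\perp$. Thus
\[
u(w)=\begin{pmatrix}1&0\\w&1\end{pmatrix},\qquad\text{and we put}\quad h_s=\begin{pmatrix}e^{-s/2}&0\\0&e^{s/2}\end{pmatrix}.
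\]
For each unimodular lattice $z$ choose, in a Borel way, a basis matrix $M(z)$ with $\|M(z)\|\lesssim\sys(z)^{1-n}$.

The proof involves parameters $i_0,N\in\N$ and $0<\theta\leq1/2$, which depend only on $\mu$ and are fixed in Subsections \ref{fibers} and \ref{finish}. The constants $c_1,c_2,c_3,C_1,C_2,C_3$ below depend only on $\mu$, and not on these parameters.

\subsection{Local coordinates}
Choose $\kappa_0>0$ with $(1-\kappa_0)(\chi+\lambda_*)>\chi$, and put $K_*=K_{m((1-\kappa_0)T)}$. Define
\[
b_1=\langle K_*e,\cdot\rangle,\quad b_2=\langle K_*e',\cdot\rangle,\quad x=\frac{b_2(\xi)}{b_1(\xi)},\quad\Lambda=h_{-T}a_TK_*^{-1}\Z^n,
\]
and set $z(s)=h_su(-x)\Lambda$ and $z=z(T)$.

In the factorization $K=K_*\mathbf n\mathbf b$ of Lemma \ref{frame} we have $x=\mathbf n_{k+1,k}$. Conjugation by $a_T$ multiplies the entries $(i,j)$ with $i>k\geq j$ by $e^T$, and expands no others. Apart from $(k+1,k)$, these entries have $\lambda_j-\lambda_i\geq\chi+\lambda_*$. The matrix $\mathbf n^{-1}u(x)$ obeys the same entrywise bounds as $\mathbf n$, and its $(k+1,k)$ entry is zero. Since $h_{-T}a_T$ is scalar on $E$, there is $c_0>0$ such that, with overwhelming probability,
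\begin{equation}\label{model}
z_T=(I+O(e^{-c_0T}))\,z .
\end{equation}
Put $\kappa=\min(\kappa_0,\eps,c_0/2)$ and $r_i=2^{-i}\kappa T$. By \eqref{model} and Theorem \ref{nondiv}, $\|M(z(T-r_i))\|\ple1$ for $0\leq i\leq i_0$, and $\|M(z)\|\ple1$.

Let $r$ be one of $r_1,\ldots,r_{i_0}$, and put $t=T-r$ and $m=m(t)$. Let $B:V\to\R^2$ have rows $b_1\gamma[t]$ and $b_2\gamma[t]$. Then
\[
\|B\|\ple e^{\lambda_Vm}\ple|(B\xi[t])_1|,\qquad|b_1\gamma[t]\wedge b_2\gamma[t]|\approx e^{2\lambda_Vm-t}.
\]
For the first lower bound, note that $\gamma[t]\xi[t]$ is a multiple of $\xi$, which is close to $\pm K_*e$. For the second, evaluate at the highest weight vector $e\wedge e'\in\bigwedge^2V$. Its image under $\gamma[t]$ is a multiple of $K_m(e\wedge e')$, and $K_m$ is close to $K_*$.

Write $B$ as a scalar multiple of $SO$, where $S\in\SL_2(\R)$ and $O$ has orthonormal rows. With $p=O\xi[t]$, the estimates above give
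\begin{equation}\label{Sbound}
\|S\|\ple e^{t/2}\ple|(Sp)_1|.
\end{equation}
The second row of $u(-x)S$ is $(-p_2,p_1)/(Sp)_1$, so $\|h_tu(-x)S\|\ple1$. Therefore $M:=M(S^{-1}\Lambda)$ satisfies $\|M\|\ple1$. We record the position transverse to $\SL_2$ by
\[
\cV=\lfloor e^{r/2}M^{-1}\Pi_0M\rfloor .
\]
Let $M_0$, a function of $\cV$, be a matrix of determinant $\pm1$ which gives the same value of $\cV$, with norm at most twice the infimum over such matrices. Then $MM_0^{-1}$ commutes with $\Pi_0$ up to an error $\ple e^{-r/2}$. Hence
\[
MM_0^{-1}=(g_E\oplus g_\perp)(I+Z),\qquad\|g_E^{\pm1}\|,\ \|g_\perp^{\pm1}\|\ple1,\qquad\|Z\|\ple e^{-r/2},
\]
where $Z$ is block off-diagonal for $E\oplus E^\perp$. Put
\[
A=Sg_E,\qquad Q=\binom{q_1}{q_2}=g_E^{-1}O,\qquad\vt=\frac{q_2(\xi[t])}{q_1(\xi[t])}.
\]
The variables $\cV,A,Q$ are $\cB_t$-measurable, and both singular values of $Q$ are $\approx1$. By (R3), $|q_1(\xi[t])|\approx1$, so $|\vt|\ple1$.

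Let $(A_1,A_2)$ be the first row of $A$. Put $D(y)=A_1+A_2y$, and let $X(y)$ be the slope of the vector $A\binom1y$. Since $B$ is proportional to $AQ$, we have $x=X(\vt)$. By \eqref{Sbound}, $\|A\|\ple e^{t/2}\approx|D(\vt)|$. Direct calculation gives
\begin{equation}\label{triangular}
u(-X(y))Au(y)=\begin{pmatrix}D(y)&A_2\\0&\det A/D(y)\end{pmatrix}.
\end{equation}
The matrix $SM=(A\oplus g_\perp)(I+Z)M_0$ is a basis of $\Lambda$, and \eqref{triangular} yields
\begin{equation}\label{forward}
h_Tu(-X(y))SM=\fB(y)\,h_ru(-y)M_0,
\end{equation}
where
\[
\fB(y)=\left[\begin{pmatrix}e^{-t/2}D(y)&e^{-t/2-r}A_2\\0&e^{t/2}\det A/D(y)\end{pmatrix}\oplus g_\perp\right]\big(I+h_ru(-y)Zu(y)h_{-r}\big).
\]
On the interval $|y-\vt|\leq e^{-r/2}$, the matrix $\fB(y)$ and its derivative have norm $\ple1$. In the same way,
\begin{equation}\label{backward}
h_{t-r}u(-x)SM=\fB^-\,h_{-r}\begin{pmatrix}1&A_2/D(\vt)\\0&1\end{pmatrix}u(-\vt)M_0,\qquad\|\fB^-\|\ple1 .
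\end{equation}

Finally let $U_0\subset\bigwedge^2V$ be the irreducible representation generated by $e\wedge e'$, and put $\omega_0=\langle e\wedge e',\cdot\rangle$. Its highest weight is the sum of those of $\bigwedge^{k-1}\R^n$ and $\bigwedge^{k+1}\R^n$. So $\dim U_0>1$; \emph{this is where $n\geq3$ is used}. The form $q_1\wedge q_2$ is proportional to $(b_1\wedge b_2)\gamma[t]$, and vanishes on the invariant subspace $U_0^\perp$. Put $\kappa_1=\min(1,\lambda_*/\chi)$. By \eqref{contract},
\begin{equation}\label{memory}
\begin{aligned}
\dist\big(A_1q_1+A_2q_2,\ \langle e,\cdot\rangle\gamma[t-r,t]\big)&\ple e^{-r},\\
\dist\big(q_1\wedge q_2,\ \omega_0\gamma[t-r,t]\big)&\ple e^{-\kappa_1r}.
\end{aligned}
\end{equation}

\subsection{Jets}
Put $L=r/N$ and $\ell=\theta L$. For $s\in\{L,2L,\ldots,r\}\cup\{r-\ell\}$ and $g=\gamma[t,t+s]$, define
\[
y_s=\frac{q_2(ge)}{q_1(ge)},\qquad\alpha_s(v)=\frac{q_1(gv)}{q_1(ge)},\qquad\beta_s(v)=e^s\frac{(q_1\wedge q_2)(ge\wedge gv)}{q_1(ge)^2}.
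\]
Then $\jj_s=(\alpha_s,\beta_s)$ is a $\cB_{t+s}$-measurable jet, and
\begin{equation}\label{jet}
\vt=y_s+e^{-s}\varphi_{\jj_s}(\xi[t+s]).
\end{equation}
By (R2) in $V$ and $U_0$, and by (R3), the quantities $|\alpha_s|$, $|\beta_s|$, and $|\alpha_s(\xi[t+s])|$ are all $\approx1$. For the lower bound on $|\beta_s|$, evaluate at $e'$.

If $s<s'$ and $g=\gamma[t+s,t+s']$, then
\begin{equation}\label{transition}
\alpha_{s'}(v)=\frac{\alpha_s(gv)}{\alpha_s(ge)},\qquad\beta_{s'}(v)=e^{s'-s}\frac{(\alpha_s\wedge\beta_s)(ge\wedge gv)}{\alpha_s(ge)^2}.
\end{equation}
For $g$ acting on $V$ we have
\begin{equation}\label{transbounds}
|\alpha_s(ge)|\approx\|g\|,\qquad\|{\textstyle\bigwedge^2}g\|\approx e^{s-s'}\|g\|^2,\qquad\|g^{\pm1}\|\ple e^{C(s'-s)}.
\end{equation}
The inverse of the map \eqref{transition} is given by the same formulas, with $g^{-1}$ in place of $g$ and $s,s'$ interchanged. Its denominator is $\alpha_{s'}(g^{-1}e)=1/\alpha_s(ge)$.

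\subsection{Conditioning on a counterexample}
Suppose that Theorem \ref{inv} fails. By \eqref{model}, along some sequence $T\to\infty$ there are $f$ with $\|f\|\leq1$ and $|w_0|\leq1$ such that $F=f\circ u(w_0)-f$ satisfies
\[
\EE\,\big|\EE[F(z)\mid\cB_{(1-\eps)T}]\big|\geq\delta,\qquad\delta=e^{-o(T)}.
\]
Consider the martingale $\EE[F(z)\mid\cB_{T-\ell}]$, as $\ell$ runs through the $i_0$ values $\theta r_i/N$. It is bounded by $2$. Stopping it when its absolute value first falls below $\delta/2$ shows that, with probability at least $\delta/4$,
\begin{equation}\label{bad}
\big|\EE[F(z)\mid\cB_{T-\ell}]\big|\geq\delta/2\quad\text{for all these }\ell.
\end{equation}

The preceding two subsections contain finitely many relations $\ple$. By a diagonal argument there is $R=e^{o(T)}$, with $R\geq2/\delta$ and $R\to\infty$, such that outside an event of probability $\delta/8$ they all hold with the factor $R$. Let $\fE$ be the event that they do and that \eqref{bad} holds. Then $\PP(\fE)\geq\delta/8$. From now on, all Shannon entropies $H$ and mutual informations $I$ refer to
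\[
\bar\PP=\PP(\,\cdot\mid\fE).
\]

The relative entropy $\mathrm{KL}(\bar\PP\|\PP)$ is $o(T)$. By the chain rule, for every $s$,
\begin{equation}\label{indep}
\mathrm{KL}\big(\bar\PP\,\big\|\,\bar\PP|_{\cB_s}\times\PP|_{\cD_s}\big)=o(T),\qquad\text{and hence}\quad I(\cB_s;\cD_s)=o(T).
\end{equation}
We will use the following consequence of the log-sum inequality. If $P_1$ is a probability measure, $P_2$ has total mass at most one, and $\cE$ is an event, then
\begin{equation}\label{KL}
P_1(\cE)\log\frac1{P_2(\cE)}\leq\mathrm{KL}(P_1\|P_2)+\log2.
\end{equation}
We say that $Y$ \emph{determines} $Y'$ if on $\fE$, given $Y$, the variable $Y'$ takes at most $R^C$ values. In that case $H(Y'\mid Y)=o(T)$.

\subsection{The fibers are large}\label{fibers}
Discretize $Q$ and $\vt$ by setting $\hat Q=\lfloor e^rQ/\|Q\|\rfloor$ and $\hat\vt=\lfloor e^r\vt\rfloor$.

\begin{proposition}\label{large}
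There is $0<c_1\leq1$ such that, if $i_0$ is large enough, then for all large $T$ some $r\in\{r_1,\ldots,r_{i_0}\}$ satisfies
\[
H(\hat Q\mid\cV,\hat\vt,\cD_t)\geq c_1r/2.
\]
\end{proposition}
\begin{proof}
For $r\in\{r_0,\ldots,r_{i_0}\}$ consider the integer matrix $W_r$ and its entropy,
\[
W_r=M(z)^{-1}h_rM(z(T-r)),\qquad\hh(r)=H(W_r\mid\cD_{T-r}).
\]
Since $\|W_r\|\leq R^Ce^{r/2}$, we have $0\leq\hh(r)\leq n^2r$. Fix $r=r_i$ with $i\geq1$, and put
\[
\Gamma(s)=M(z(s))^{-1}h_su(-x)SM\in\GL_n(\Z).
\]
Then $W_r=\Gamma(T)\Gamma(t)^{-1}$, $W_{2r}=\Gamma(T)\Gamma(t-r)^{-1}$, and $\|\Gamma(t)\|\leq R^C$. Two elements of $\GL_n(\Z)$ which lie in the same right translate of the ball of radius $R^C$ differ by an integer matrix of norm at most $R^C$. So \eqref{forward} shows that $(\cV,\hat\vt)$ determines $\Gamma(T)$. It also shows that $(\cV,\Gamma(T))$ determines $\hat\vt$, because $h_ru(y)h_{-r}=u(e^ry)$. We estimate $H(\cV,\hat Q\mid\cD_t)$ from both sides.

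\emph{Lower bound.} The data $(\cV,\hat Q,\cD_{t-r})$ give $\vt$ to within $R^Ce^{-r}$. By the first line of \eqref{memory}, they give $[A_1:A_2]$, and hence $A_2/D(\vt)$, to the same accuracy. By \eqref{forward} and \eqref{backward} they determine $\Gamma(T)$ and $\Gamma(t-r)$, and therefore $W_{2r}$. Thus
\[
H(\cV,\hat Q\mid\cD_{t-r})\geq\hh(2r)-o(T).
\]
Partition the projective space of $U_0^*$ into cubes of side comparable to $e^{-\kappa_1r}$, and let $\Sigma$ be the cube containing $\omega_0\gamma[t-r,t]$. This variable is measurable for both $\cD_{t-r}$ and $\cB_t$. By the second line of \eqref{memory}, it is determined by $\hat Q$. Since $\dim U_0>1$, we may apply (R2) with a vector annihilated by a point of a given cube. This shows that every value of $\Sigma$ has $\PP$-probability at most $e^{-c_1r}$, where $0<c_1\leq1$ depends only on $\mu$. Hence $H(\Sigma)\geq c_1r-o(T)$, and by \eqref{indep} the same bound holds for $H(\Sigma\mid\cD_t)$. Consequently
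\begin{equation}\label{lower}
\begin{aligned}
H(\cV,\hat Q\mid\cD_t)&\geq H(\Sigma\mid\cD_t)+H(\cV,\hat Q\mid\cD_{t-r})-o(T)\\
&\geq c_1r+\hh(2r)-o(T).
\end{aligned}
\end{equation}

\emph{Upper bound.} Write $\Gamma=\Gamma(T)$, so that $H(\Gamma\mid\cD_t)\leq\hh(r)+o(T)$. Under $\bar\PP$, draw a second future $\cD'_t$, conditionally independent of $\cD_t$ given $\cB_t$. It produces $\vt'$ and $\Gamma'$. Fix $\eps'>0$. If this future were drawn from $\PP$, then by (R3) the event $|\vt-\vt'|<e^{-\eps'T}$ would have exponentially small probability. By \eqref{indep} and \eqref{KL}, its actual probability is $o(1)$.

Take two outcomes outside this event with the same $(\Gamma,\Gamma')$. Distinguish them by superscripts, and put $Y=M_0^{(2)}(M_0^{(1)})^{-1}$. By \eqref{forward},
\[
\|h_ru(-\vt^{(2)})\,Y\,u(\vt^{(1)})h_{-r}\|\leq R^C,
\]
and likewise with primes. So the block of $Y$ from $E$ to $E^\perp$ is at most $R^Ce^{-r/2}$ on both vectors $(1,\vt^{(1)})$ and $(1,\vt'^{(1)})$. The block from $E^\perp$ to $E$ obeys the same bound after composition with either form $(-\vt^{(2)},1)$ or $(-\vt'^{(2)},1)$. Both blocks therefore have norm at most $R^Ce^{\eps'T-r/2}$, and $|\cV^{(1)}-\cV^{(2)}|\leq R^Ce^{\eps'T}$. Since $\cV$ takes at most $e^{CT}$ values and $\eps'$ is arbitrary, $H(\cV\mid\Gamma,\Gamma')=o(T)$. Moreover
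\[
I(\cV;\cD'_t\mid\Gamma,\cD_t)\leq I(\cB_t,\cD_t;\cD'_t)=I(\cB_t;\cD'_t)=o(T).
\]
It follows that $H(\cV\mid\Gamma,\cD_t)\leq H(\Gamma'\mid\cD'_t)+o(T)\leq\hh(r)+o(T)$. Revealing $\Gamma$, then $\cV$, then $\hat Q$, we obtain
\begin{equation}\label{upper}
H(\cV,\hat Q\mid\cD_t)\leq2\hh(r)+H(\hat Q\mid\cV,\hat\vt,\cD_t)+o(T).
\end{equation}

The numbers $\hh(r_i)/r_i$ lie in $[0,n^2]$. So for some $r=r_i$ with $i\geq1$ we have $2\hh(r)-\hh(2r)\leq2n^2r/i_0$. Take $i_0\geq8n^2/c_1$ and compare \eqref{lower} with \eqref{upper}.
\end{proof}

Fix this $r$ for the rest of the section.

\subsection{The image is sparse}
Put $L'=C_1L$, where $C_1\geq2$ is an integer chosen below, and define
\[
J_s=\lfloor e^{r-s}\jj_s\rfloor,\qquad\bar J_s=\lfloor e^{-L'}J_s\rfloor .
\]
The two fixed coordinates of a jet are left unrounded, so that $e^{s-r}J_s$ is a jet. Call $s$ \emph{admissible} if it is a multiple of $L$ in $[L,r-2L']$.

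By \eqref{transbounds}, the map \eqref{transition} is $R^C$-Lipschitz on the $R^{-C}$-neighborhood of $\jj_s$. If $s'=s+L$, its inverse expands the distance between two outcomes in $\fE$ with the same $g$ by at most $e^{CL}$. So we can choose $C_1$ such that, for admissible $s$,
\begin{equation}\label{chain}
(J_{s+L},\cD_t)\text{ determines }\bar J_s,\qquad(\bar J_s,\cD_t)\text{ determines }J_{s+L'}.
\end{equation}

\begin{lemma}\label{sparse}
There is $c_2>0$ with the following property. Let $s$ be admissible, and fix the values of $\cV$, $\cD_t$, and $J_s$. Then the integers within $R^C$ of a value taken by $e^r\vt$ on $\fE$ number at most $e^{(1-2c_2)\ell}$ in every interval of length $e^\ell$.
\end{lemma}
\begin{proof}
Put $s_1=r-\ell$. Let $\jj=(\alpha,\beta)$ be the image of $e^{s-r}J_s$ under the map \eqref{transition} from $s$ to $s_1$. It depends only on the fixed data, it is $R^C$-bounded, and $|\jj-\jj_{s_1}|\leq R^Ce^{-2L'}$. Let $\sigma$ be the image of $\nu$ under $e^\ell\varphi_\jj$, and put $v_1=e^ry_{s_1}$. By \eqref{jet}, $e^r\vt-v_1$ is within $1$ of a number depending only on the fixed data. So it is enough to bound the set of values of $v_1$.

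Take an outcome in $\fE$. To compute the conditional expectation in \eqref{bad}, we replace $\xi[T-\ell]$ by an independent $\xi'$ with law $\nu$. This replaces $\vt$ by $\vt'=y_{s_1}+e^{-s_1}\varphi_{\jj_{s_1}}(\xi')$. By \eqref{forward}, it replaces $z$ by $\fB(\vt')h_ru(-\vt')M_0\Z^n$. Outside a set of $\xi'$ of measure $e^{-c\ell}$ we have $|\alpha(\xi')|\geq e^{-\ell/10}$, and then
\[
|\vt'-\vt|\leq e^{2\ell-r},\qquad e^r\vt'=v_1+e^\ell\varphi_\jj(\xi')+O(e^{-\ell}).
\]
Applying $u(w_0)$ to the lattice subtracts $e^{-T}w_0$ from $X(\vt')$. Since $X'=\det A/D^2$, this adds $w_1+O(e^{-\ell})$ to $e^r\vt'$, where $w_1=-e^{-t}w_0/X'(\vt)$ satisfies $|w_1|\leq R^C$. In both lattices the factor $\fB(\cdot)$ differs from $\fB(\vt)$ by $O(e^{-\ell})$.

Now round $\fB(\vt)$ and $w_1$ to points $\fB$ and $w_2$ of nets of mesh $R^{-C}$. There are at most $R^C$ possibilities. Define
\[
\phi(y)=f\big(\fB u(-y)h_rM_0\Z^n\big),\qquad\Phi(v)=\int\big(\phi(v+y+w_2)-\phi(v+y)\big)\,d\sigma(y).
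\]
By \eqref{bad}, $|\Phi(v_1)|\geq\delta/4$. The function $\phi$ is bounded by $1$ and is $R^C$-Lipschitz.

The Fourier multiplier taking $\phi$ to $\Phi$ has modulus $|e^{i\tau w_2}-1|\,|\hat\sigma(\tau)|$, which is at most $e^{-c'\ell}$ for some $c'=c'(\mu)>0$. For $|\tau|\leq e^{-\ell/2}$ this is due to the first factor. For larger $|\tau|$ it follows from Lemma \ref{fourier} with $\jj'=(\alpha,0)$.

Let $I$ be an interval of length $e^\ell$. By (R3), $\sigma$ gives exponentially small mass to $|y|>e^{(1+c')\ell}$. So cutting $\phi$ off at distance $3e^{(1+c')\ell}$ from $I$, by a Lipschitz function, changes $\Phi$ on $I$ by an exponentially small amount. After this change, Plancherel's theorem gives $\|\Phi\|_2^2\lesssim e^{(1-c')\ell}$. By the Lipschitz bound, at most $R^Ce^{(1-c')\ell}$ unit intervals in $I$ contain a point where $|\Phi|\geq\delta/8$. Sum over the nets and take $c_2=c'/3$.
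\end{proof}

\subsection{End of the proof}\label{finish}
Put $\theta=c_1/(100\dim V)$. We show that Proposition \ref{large} and Lemma \ref{sparse} are incompatible when $N$ is large.

\emph{Step 1: choice of a time.} Let $\cA=(\cV,\cD_t,\lfloor e^{-L'}\hat\vt\rfloor)$, and for admissible $s$ set
\[
E_s=H(J_s\mid\bar J_s,\cA),\qquad I_s=I(\hat\vt;J_s\mid\bar J_s,\cA).
\]
Given $\bar J_s$, the variable $J_s$ takes at most $e^{C_2L}$ values, so $E_s\leq C_2L$.

The map $Q\gamma[t,t+L]$ is proportional to $(\alpha_L,\,y_L\alpha_L+e^{-L}\beta_L)$. By \eqref{jet}, the data $(J_L,\hat\vt,\cD_t)$ therefore leave at most $e^{CL}$ possibilities for $\hat Q$. So Proposition \ref{large} gives $H(J_L\mid\cA)\geq c_1r/2-CL$. By the chain rule and the first half of \eqref{chain},
\[
H(J_L\mid\cA)\leq\sum_sE_s+H(J_{r-2L'+L})+o(T)\leq\sum_sE_s+CL .
\]
The constant $C$ is independent of $N$, and $r=NL$. So for large $N$ we have $\sum_sE_s\geq c_1NL/3$, and at least $c_1N/(6C_2)$ admissible times satisfy $E_s\geq c_1L/6$.

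By the second half of \eqref{chain},
\[
I_s\leq H(\hat\vt\mid J_{s+L'},\cA)-H(\hat\vt\mid J_s,\cA)+o(T).
\]
These entropies lie between $0$ and $L'+1$, so the sum telescopes to $\sum_sI_s\leq2C_1L'$. Hence some admissible $s$ has both
\begin{equation}\label{choice}
E_s\geq c_1L/6\qquad\text{and}\qquad I_s\leq C_3L/N .
\end{equation}

For this $s$ write $J=J_s$, $\cD=\cD_{t+s}$, and $v=\lfloor e^ry_s\rfloor$. Let $\cC$ consist of $\cV$, $\bar J_s$, $\lfloor e^{-L'}v\rfloor$, and the $g_i$ with $m(t)<i\leq m(t+s)$. Then $(\cC,J,v)$ is $\cB_{t+s}$-measurable. Define
\[
P_J=\lfloor e^{r-s}\varphi_{e^{s-r}J}(\xi[t+s])\rfloor,\qquad w=v+P_J .
\]
By \eqref{jet}, $|w-e^r\vt|\leq R^C$, and $(\cC,\cD)$ and $(\bar J_s,\cA)$ determine each other. So \eqref{choice} becomes
\begin{equation}\label{choice2}
H(J\mid\cC,\cD)\geq c_1L/6-o(T),\qquad I(w;J\mid\cC,\cD)\leq C_3L/N+o(T).
\end{equation}

\emph{Step 2: a coupling.} Let $J'$ be a conditionally independent copy of $J$ given $(\cC,\cD,w)$, and put $v'=w-P_{J'}$. Then $(\cC,J',v',\cD)$ has the same law as $(\cC,J,v,\cD)$. In the following formulas everything is conditioned on $\cC$. The letter $p$ denotes $\bar\PP$-probabilities, and $\rho$ denotes conditional densities of $\cD$ relative to its law under $\PP$.

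The law $P_1$ of $(J,v,J',\cD)$ has density
\[
\frac{p(J)\,p(v\mid J)\,\rho(\cD\mid J,v)\cdot p(J')\,p(v'\mid J')\,\rho(\cD\mid J',v')}{\rho(\cD)\,p(w\mid\cD)}
\]
with respect to the product of counting measure and $\PP|_\cD$. Let $P_2$ have density
\[
p(J)\,p(J')\sqrt{p(v\mid J)\,p(v'\mid J')} .
\]
Its total mass is at most one, by the Cauchy--Schwarz inequality in $v$. Give $\cC$ its $\bar\PP$-law under both $P_1$ and $P_2$. The mean of $\log\rho(\cD\mid J,v)$ is $o(T)$ by \eqref{indep}, and the mean of $\log\rho(\cD)$ is nonnegative. Since $H(v\mid J,\cC)\geq H(w\mid J,\cC,\cD)$, we get from \eqref{choice2} that
\begin{equation}\label{KLsmall}
\mathrm{KL}(P_1\|P_2)\leq H(w\mid\cC,\cD)-H(v\mid J,\cC)+o(T)\leq C_3L/N+o(T).
\end{equation}

\emph{Step 3: an event which is likely under $P_1$.} Let $\cE_1=\{|J-J'|\geq e^{2\ell}\}$. By \eqref{choice2}, for large $N$,
\[
H(J\mid J',\cC)\geq H(J\mid w,\cC,\cD)\geq c_1L/7 .
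\]
On the other hand,
\[
H(J\mid J',\cC)\leq4\ell\dim V+P_1(\cE_1)\,C_2L+O(1).
\]
By the choice of $\theta$, this gives $P_1(\cE_1)\geq c_1/(10C_2)$.

Divide $\Z$ into blocks of $\lfloor e^\ell\rfloor$ consecutive integers. Given $(\cC,J)$, call an integer \emph{heavy} if its probability as a value of $v$ is positive and at least $e^{-(1-c_2)\ell}$ times that of its block. Each block contains at most $e^{(1-c_2)\ell}$ heavy integers. By Lemma \ref{sparse}, $v$ lies $\bar\PP$-almost surely in a set $\mathcal S(\cC,J,\cD)$ with at most $e^{(1-2c_2)\ell}$ points in each block. If $\cD$ were independent of $(\cC,J,v)$, the probability that $v$ lies in this set and is not heavy would be at most $e^{-c_2\ell}$. By \eqref{indep} and \eqref{KL}, the event $\cE_2$ that $v$ is heavy has $P_1(\cE_2)=1-o(1)$.

\emph{Step 4: the same event is unlikely under $P_2$.} Fix $\cC,J,J'$ with $p(J)p(J')>0$ and $|J-J'|\geq e^{2\ell}$. The $P_2$-mass of $\cE_2$, divided by $p(J)p(J')$, is
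\begin{equation}\label{bilinear}
\int\sum_va(v)\,b(v+P_J-P_{J'})\,d\nu .
\end{equation}
Here $a,b\geq0$ have $\ell^2$ norm at most one, and $a$ is supported on the heavy integers. Let $\sigma$ be the image of $\nu$ under $e^{r-s}(\varphi_{e^{s-r}J}-\varphi_{e^{s-r}J'})$. This function differs from $P_J-P_{J'}$ by at most $1$. Put $\tilde a=\sum_va(v)1_{[v-3,v+3]}$, and define $\tilde b$ likewise. By positivity, \eqref{bilinear} is at most
\[
\int(\tilde a*\sigma)\,\tilde b\lesssim\|\tilde a*\sigma\|_2 .
\]

Put $\Omega=e^{-(1-c_2/2)\ell}$ and $\phi_\Omega(y)=\Omega\phi(\Omega y)$, where $\phi$ is a fixed Schwartz function whose Fourier transform equals $1$ on $[-1,1]$. The support of $\tilde a$ fills a proportion $O(e^{-c_2\ell/2})$ of every interval of length $1/\Omega$. By the Cauchy--Schwarz inequality, $\|\phi_\Omega*\tilde a\|_2\lesssim e^{-c_2\ell/4}$. The remainder $\tilde a-\phi_\Omega*\tilde a$ has its spectrum in $|\tau|\geq\Omega$. There $|\tau|\,|J-J'|\geq e^\ell$, so $|\hat\sigma(\tau)|\lesssim e^{-c\ell}$ by Lemma \ref{fourier}. Altogether,
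\[
P_2(\cE_1\cap\cE_2)\leq e^{-c_3\ell}.
\]

Now apply \eqref{KL} to $\cE_1\cap\cE_2$. By Step 3 and \eqref{KLsmall},
\[
\frac{c_1}{11C_2}\,c_3\theta L\leq\frac{C_3L}N+o(T).
\]
For fixed $N$, the length $L$ is comparable to $T$. If $N$ was chosen large enough, this is a contradiction, and Theorem \ref{inv} follows. \qed

\section{Proof of Theorem \ref{main}}\label{sectionmain}
We can now prove the main result.

\begin{theorem}\label{main}
If $n\geq3$ and $1\leq k\leq n-1$, then the Furstenberg measure of $\mu$ on $\Gr(k,n)$ satisfies the Khinchine--Groshev theorem.
\end{theorem}

\subsection{Lattice points in boxes}
Fix $0<\eps<1$. A \emph{weight} is a $\cB_{(1-\eps)T}$-measurable variable $Y$ with values in $[0,1]$. Apply Theorem \ref{inv} repeatedly, using $\|f\circ g\|\lesssim\|g\|^C\|f\|$. This gives $c=c(\eps,\mu)>0$ such that
\begin{equation}\label{average}
\EE[Yf(y)]=\EE\Big[Y\frac1{|I|}\int_If(u(w)y)\,dw\Big]+O(e^{-cT}).
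\end{equation}
Here $Y$ is any weight, $y=dz_T$ for a positive diagonal $d\in G$ with $\|d^{\pm1}\|\leq e^{cT}$, $\|f\|\leq e^{cT}$, and $I$ is an interval in $[-e^{cT},e^{cT}]$.

Our test functions are of the form $f_\phi(y)=\max_{v\in y\setminus\{0\}}\phi(v)$, where $\phi:\R^n\to[0,1]$ is supported in $[-2,2]^n$. They satisfy $\|f_\phi\|\lesssim1+\mathrm{Lip}(\phi)$. For $0<p\leq1$ let
\[
B(p)=\{v:|v_{k+1}|\leq p,\ |v_i|\leq1\text{ for }i\neq k+1\}.
\]

\begin{lemma}\label{box}
Let $B$ be a centered coordinate box with sides in $[T^{-C_0},T^{C_0}]$, and let $Y$ be a weight. For large $T$,
\[
\EE\big[Y\,1_{\{z_T\cap B\neq\{0\}\}}\big]\leq C\vol(B)\,\EE[Y]+e^{-cT},
\]
where $C$ depends only on $n$.
\end{lemma}
\begin{proof}
We may assume that $\vol(B)\leq1$. After a diagonal change of coordinates $y=dz_T$, the box becomes $B(p)$. Put $S=e^{c'T}$ with $c'>0$ small. The part of $B(p)$ where $|v_k|\leq S^{-1/4}$ is a box of exponentially small volume. By Theorem \ref{nondiv}, applied after making it a cube, it contains no nonzero point of $y$, with overwhelming probability. Let $\phi$ be an $S$-Lipschitz function which equals $1$ on the rest of $B(p)$ and is supported in $2B(p)\cap\{|v_k|\geq S^{-1/4}/2\}$.

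Let $\varrho$ be a power of two between $S^{-1/4}/4$ and $2$, and let $v\in y$ satisfy $\varrho\leq|v_k|\leq2\varrho$. Then $\phi(u(w)v)\neq0$ on a set of $w$ of measure at most $4p/\varrho$. If this happens for some $w\in[0,S]$, then $v$ lies in the box
\[
|v_k|\leq2\varrho,\qquad|v_{k+1}|\leq3S\varrho,\qquad|v_i|\leq2\text{ for the other }i.
\]
Its volume is comparable to $S\varrho^2\gtrsim S^{1/2}$. Make it a cube and apply Theorem \ref{nondiv} again. With overwhelming probability the lattice then has a basis shorter than the side of the cube, so the box contains $O(S\varrho^2)$ lattice points. There are $O(T)$ values of $\varrho$. Hence, with overwhelming probability,
\[
\frac1S\int_0^Sf_\phi(u(w)y)\,dw\lesssim\frac1S\sum_\varrho S\varrho^2\,\frac p\varrho\lesssim p .
\]
Now use \eqref{average}.
\end{proof}

Given $\psi$, put
\[
\psi_j=\psi(2^j),\qquad p_j=2^{jk}\psi_j^l,\qquad T_j=\tfrac nl\,j\log2 .
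\]
The series \eqref{series} converges if and only if $\sum p_j$ does. Let
\[
y_j=D_jK^{-1}\Z^n,\qquad D_j=\diag\big(2^{-j}I_k,\ p_j\psi_j^{-1},\ \psi_j^{-1}I_{l-1}\big)\in G.
\]
If $j^{-2}\leq p_j\leq1$, then $y_j=d_jz_{T_j}$ with $\|d_j^{\pm1}\|\leq j^C$. The points of $y_j\cap B(p_j)$ correspond to the $v\in\Z^n$ for which the first $k$ coordinates of $K^{-1}v$ are at most $2^j$, and the others at most $\psi_j$, in absolute value. Note that the distance from $(q,p)$ to the graph of $\Theta$ is comparable to $\|\Theta q-p\|_\infty$, with constants depending only on a bound for $\|\Theta\|$.

\subsection{Convergence}
Suppose that $\sum p_j<\infty$. Enlarge the numbers $\psi_j$ so that $p_j\geq j^{-2}$; the sum stays finite. By Lemma \ref{box} and the Borel--Cantelli lemma, almost surely, for each integer $C$, the set $y_j\cap CB(p_j)$ is trivial for all large $j$. A solution with $2^j\leq\|q\|_\infty<2^{j+1}$ would give a nonzero point of this set, for some $C$ depending only on $\Theta$. So there are finitely many solutions.

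\subsection{Divergence}
Suppose that $\sum p_j=\infty$. We will prove the following.
\begin{quote}
$(*)$ Almost surely, for infinitely many $j$ there is $v\in\Z^n$ with $2^j\lesssim|v|\lesssim2^j$ whose distance to the $k$-plane of $\eta$ is $\lesssim\psi_j$.
\end{quote}
This suffices. Indeed, for each integer $C$ we can apply $(*)$ to $q\mapsto\psi(Cq)/C$, whose series also diverges, and then take $C$ large in terms of $\|\Theta\|$.

Replacing $\psi(q)$ by $\min(\psi(q),q^{-k/l})$ preserves monotonicity and divergence, so we may assume that $p_j\leq1$. We use only the indices $j$ with $p_j\geq j^{-2}$, over which $\sum p_j$ still diverges. Fix an event $\cE\in\bigcup_t\cB_t$ of positive probability. Its indicator is a weight for all large $T$. The constants below do not depend on $\cE$, although the index from which the estimates hold may.

Let $\theta>0$ be a small constant. Let $\phi_j$ be a $j^C$-Lipschitz function which equals $1$ on $B(p_j)\cap\{|v_k|\geq\theta\}$ and is supported in $2B(p_j)\cap\{|v_k|\geq\theta/2\}$. Let $\rho$ be a Lipschitz function on lattices, with values in $[0,1]$, equal to $1$ where $\sys\geq\theta^2/3$ and to $0$ where $\sys\leq\theta^2/6$. Put $f_j=\rho f_{\phi_j}$ and $X_j=f_j(y_j)$. Then $(*)$ follows if $\sum X_j=\infty$ almost surely. By Lemma \ref{box},
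\begin{equation}\label{first}
\EE[YX_j]\leq Cp_j\EE[Y]+e^{-cj}
\end{equation}
for every weight $Y$ at $T=T_j$.

\emph{First moment.} Fix $\theta$ so small that, by Lemma \ref{box}, with conditional probability at least $1/2$ given $\cE$, the lattice $y_j$ has no nonzero point in $[-1,1]^n\cap\{|v_k|\leq\theta\}$. In that case $\sys(y_j)\geq\theta$, and Minkowski's theorem provides $v\in y_j\cap[-1,1]^n$ with $|v_k|>\theta$. Then $f_j(u(w)y_j)=1$ whenever $|w+v_{k+1}/v_k|\leq p_j$. Applying \eqref{average} with $I=[-2/\theta,2/\theta]$ gives
\begin{equation}\label{firstlower}
\EE[1_\cE X_j]\geq\tfrac\theta4\,p_j\PP(\cE)-O(e^{-cj}).
\end{equation}

\emph{Nearby indices.} Put $\varrho_j=2^{-j}\psi_j$, so that $D_ju(w)D_j^{-1}=u(wp_j/\varrho_j)$. Let $y$ be any lattice. Where $\rho\neq0$, a bounded region contains boundedly many lattice points. Hence within any interval of length $\varrho_j/p_j$, the set of $w$ with $f_j(D_ju(w)y)\neq0$ is covered by $O(1)$ intervals of length $\varrho_j$.

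Let $i<j$, and let $I$ have length $\max(\varrho_i/p_i,\varrho_j/p_j)$. Then
\[
\frac1{|I|}\int_If_i(D_iu(w)y)f_j(D_ju(w)y)\,dw\lesssim\frac{p_i}{\varrho_i}\Big(1+\frac{\varrho_ip_j}{\varrho_j}\Big)\varrho_j\leq2^{i-j}p_i+p_ip_j ,
\]
because $\psi$ is nonincreasing. Suppose that $j\leq(1+c_0)i$, where $c_0>0$ is small. Then the norm of $X_iX_j$ as a function of $y_j$, and the length of the corresponding interval for $y_j$, are at most $e^{Cc_0j}$. So for a suitable $c_0$ we may apply \eqref{average} with $\eps=1/2$, and we obtain
\begin{equation}\label{near}
\EE[1_\cE X_iX_j]\lesssim(2^{i-j}p_i+p_ip_j)\PP(\cE)+e^{-cj}.
\end{equation}

\emph{Distant indices.} Suppose that $j>(1+c_0)i$. Define $\eps$ by $1-2\eps=1/(1+c_0)$, and put $m=m((1-\eps)T_j)$. Since $T_i\leq(1-2\eps)T_j$, Lemma \ref{frame} shows that, with overwhelming probability at $T=T_j$,
\[
a_{T_i}K^{-1}=(I+O(e^{-cj}))\,a_{T_i}K_m^{-1}.
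\]
Thus $1_\cE X_i$ is within $O(e^{-cj})$ in $L^1$ of the weight $1_\cE f_i(D_iK_m^{-1}\Z^n)$. Using \eqref{first} twice,
\begin{equation}\label{far}
\EE[1_\cE X_iX_j]\lesssim p_ip_j\PP(\cE)+e^{-ci}p_j+e^{-cj}.
\end{equation}

Let $\Sigma_N$ and $P_N$ be the sums of $X_j$ and of $p_j$ over the indices $j\leq N$ in use. By \eqref{first}--\eqref{far},
\[
\EE[\Sigma_N\mid\cE]\geq cP_N-O_\cE(1),\qquad\EE[\Sigma_N^2\mid\cE]\leq CP_N^2+O_\cE(P_N).
\]
Since $P_N\to\infty$, the Paley--Zygmund inequality gives $\PP(\sum X_j=\infty\mid\cE)\geq c$, with $c>0$ independent of $\cE$. By L\'evy's zero--one law, $\sum X_j=\infty$ almost surely. This proves $(*)$, and with it Theorem \ref{main}. \qed

\end{document}
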